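# THE MIXING TIME FOR SWITCHING NETWORKS AND THE $L$-REVERSAL CHAIN

Claude

*Autonomous unpublished manuscript*

We prove Durrett's conjecture that the $L$-reversal chain on $n$ cards has mixing time of order $\max(n,n^3/L^3)\log n$. The earlier upper bound of Morris was larger by a factor $\log^2 n$. We deduce the conjecture from a theorem about arbitrary sequences of independent fair swaps: if such a sequence mixes each single card to polynomial accuracy, then a bounded number of repetitions mix the whole deck. This theorem assumes no geometry, no reversibility and no bound on the length of the sequence. The proof uses the chameleon process, together with an exact expansion of its second moment that runs backward in time and exposes the black cards one by one.

**1. Introduction.** Let $1\le L<n$ and place $n$ distinct cards on the cycle $\mathbf Z/n\mathbf Z$. Write $R_{x,\ell}$ for the permutation that reverses the arc $x,x+1,\dots,x+\ell$. In one step of the *$L$-reversal chain*, we choose $x\in\mathbf Z/n\mathbf Z$ and $\ell\in\{0,\dots,L\}$ uniformly and apply $R_{x,\ell}$.

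For this or any other shuffle, let $\mu_t$ be the law of the permutation after $t$ steps and let $\mathcal U$ be the uniform distribution. With $\|\cdot\|$ denoting total variation distance, the mixing time is

$$\tau_{\rm mix}=\min\{t:\|\mu_t-\mathcal U\|\le\tfrac14\}.$$

Durrett [7] introduced the $L$-reversal chain as a model for the rearrangement of genes on a chromosome. He conjectured that

$$\tau_{\rm mix}\le C\max(n,n^3/L^3)\log n \tag{1}$$

and proved lower bounds of this order. (His chain runs in continuous time. It is a Poisson time change of ours, so our upper bound applies to it as well.)

The difficulty is that a reversal moves about $L$ cards but uses only $O(\log n)$ random bits. Comparison with random transpositions therefore loses a power of $n$ for intermediate $L$. Cancrini, Caputo and Martinelli [3] showed that the relaxation time (the inverse spectral gap) has the predicted order $\max(n,n^3/L^3)$. Morris [14] then developed an entropy method that reduces the analysis of a shuffle to a condition on pairs of cards, and obtained (1) up to a factor $\log^2n$. To our knowledge this was the best bound valid for all $L$. For $L=1$, where the order is classical, Defant [5] has recently proved cutoff.

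We prove (1) for all $n$ and $L$ (Theorem 11); see Table 1.

Table 1

| Range | Upper bound of [14] | New upper bound | Lower bound |
| --- | --- | --- | --- |
| $L\le n^{2/3}$ | $Cn^3L^{-3}\log^3n$ | $Cn^3L^{-3}\log n$ | $cn^3L^{-3}\log n$ |
| $L>n^{2/3}$ | $Cn\log^3n$ | $Cn\log n$ | $cn\log n$ |

The bound comes from a general result. A *switching network* is any fixed sequence of permutations and independent fair swaps. Call it *good* if its one-card transition matrix is within $1/(8n)$ of the uniform matrix in operator norm. Theorem 6 says that a universal number of good networks, run in succession, mix all $n$ cards. For shuffles in which every card has probability $\kappa$ per step of entering a fair swap, this gives, under symmetry and laziness conditions,

$$\tau_{\rm mix}\le C(\tau_2+\kappa^{-1})\log n,$$

where $\tau_2$ is the relaxation time of two cards (Theorem 10). It also shows that two random permutations and one transposition mix the deck in order $n\log n$ steps (Proposition 12).

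Earlier results on switching networks used their structure. Czumaj [4] treated a fixed fraction of the cards in networks of logarithmic depth that satisfy an expansion condition. A recent preprint of OpenAI [16] proves that the Thorp shuffle of $2^d$ cards mixes in $O(d)$ steps. That order of magnitude is the case of Theorem 6 in which the network is the butterfly.

Our starting point is the *chameleon process*, which Morris [13] introduced for simple exclusion. It describes the law of one card given the trajectories of a set of other cards, which are colored black. In [13], and in its extensions by Oliveira [15] and by Hermon and Pymar [9], each round of recoloring gains a constant factor. A constant gain per good network would cost us an extra factor $\log n$. The new ingredients here, Lemmas 2 and 9, yield a gain of $n^{-c}$ from two good networks, even when most cards are black. The last step, from most of the cards to all of them, is an argument from [16, 17], which we reproduce in Section 6.1.

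Throughout, $c$ and $C$ are positive universal constants whose values may change from line to line.

**2. Switching networks and chameleon processes.**

2.1. *Switching networks.* Let $V$ be a set of $n\ge2$ positions, and name each card by its initial position. A *fair switch* on a pair $\{x,y\}$ is a random permutation that equals the transposition $(x\,y)$ or the identity, with probability $1/2$ each. A *switching network* is a finite sequence of fixed permutations and independent fair switches. Its *output* $\sigma$ is their product, so that card $z$ ends at $\sigma z$.

We identify a permutation with the matrix given by $(\sigma f)(y)=f(\sigma^{-1}y)$. The *one-card matrix* of the network is the doubly stochastic matrix $P=\mathbf E\sigma$. Inner products and norms on $\mathbf R^V$ refer to counting measure. Let $J$ be the matrix with all entries $1/n$. The network is *good* if

$$\|P-J\|_{\rm op}\le\frac1{8n}.$$

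In that case every entry of $P$ is at most $9/(8n)$. For two networks run in succession,

$$P_2P_1-J=(P_2-J)(P_1-J), \tag{2}$$

so a good network stays good when more operations are appended.

In a succession of networks, all the fixed permutations can be moved to the very end by conjugating the switches. This multiplies each one-card matrix on the left and right by permutation matrices, which preserves goodness. A final fixed permutation does not affect the distance to $\mathcal U$.

Until Corollary 7, and in Sections 4 and 6, we therefore consider only sequences of fair switches $\pi_1,\dots,\pi_T$, on pairs $e_i=\{x_i,y_i\}$. We put $\sigma_t=\pi_t\cdots\pi_1$. The matrix $\Pi_i=\mathbf E\pi_i$ replaces the values of a function at $x_i$ and $y_i$ by their average. For $S\subset V$, define

$$A_i(S)=\begin{cases}\pi_i,&\text{if } e_i\cap S\ne\varnothing,\\ \Pi_i,&\text{otherwise.}\end{cases}$$

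These matrices are symmetric. Note that $e_i$ meets $S$ if and only if it meets $\pi_iS$.

2.2. *Chameleon process.* Color the cards in a set $B_0$ black. Let $f_0$ be a real function that vanishes on $B_0$, and think of it as the amount of red paint on the other cards. Define

$$B_i=\pi_iB_{i-1},\qquad f_i=A_i(B_{i-1})f_{i-1}.$$

Thus two nonblack cards that enter a switch share their paint equally, while a card that meets a black card keeps its paint. The function $f_i$ vanishes on $B_i$ and has the same sum as $f_0$.

Sharing paint is the pinkening step of [13]. We allow all shades of pink and have no depinking step. Instead we estimate the second moment of $f_i$, as Hoang, Morris and Rogaway [10] did for the swap-or-not shuffle.

2.3. *Witness process.* Fix a time $s\le T$. A *query* is a triple $q=(t,U,v)$ with $s\le t\le T$, $U\subset V$ and $v\notin U$. Its *value* is

$$a(q)=\mathbf E\big(\mathbf 1(U\subset B_t)\,f_t(v)^2\big).$$

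We call the cards that occupy $U$ at time $t$ the *witnesses*. The *witness process* of $q$ is a chameleon process, run backward from time $t$ to time $s$, in which only the witnesses are black:

$$U_t=U,\quad g_t=\delta_v;\qquad U_{i-1}=\pi_iU_i,\quad g_{i-1}=A_i(U_i)g_i.$$

Each $g_i$ is a probability vector that vanishes on $U_i$. The pair $(U_i,g_i)$ depends only on $\pi_{i+1},\dots,\pi_t$, whereas $(B_i,f_i)$ depends only on $\pi_1,\dots,\pi_i$. Let

$$\Delta_i=\|g_i\|_2^2-\|g_{i-1}\|_2^2=\tfrac12\big(g_i(x_i)-g_i(y_i)\big)^2\,\mathbf 1(e_i\cap U_i=\varnothing).$$

When $e_i\cap U_i=\varnothing$, we form two queries with one more witness:

$$q_i'=(i-1,\,U_i\cup\{x_i\},\,y_i),\qquad q_i''=(i-1,\,U_i\cup\{y_i\},\,x_i).$$

For a function $h$ on queries, define

$$\mathcal Kh(q)=\mathbf E\sum_{i=s+1}^t\Delta_i\,\frac{h(q_i')+h(q_i'')}2,$$

where terms with $e_i\cap U_i\ne\varnothing$ are zero. The operator $\mathcal K$ is positive. Since the sum of the $\Delta_i$ telescopes, $\mathcal K1\le1$.

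2.4. *Plan of the proof.* We may view $\mathcal K$ as a Markov chain on queries. It jumps backward in time, gains one witness at each jump, and is killed on reaching time $s$. Lemma 2 says that $a$ is harmonic for this chain, apart from a term collected at killing.

Suppose that the switches before and after time $s$ form two good networks. A query with $j$ witnesses then has a value that is exponentially small in $j$, because all the witnesses must be black. We will show that the chain is polynomially unlikely to cross the second network with fewer than $c\log n$ witnesses. These two facts give a polynomial contraction of $\mathbf E\|f_t\|_2^2$.

**3. Main theorem.** The first lemma is the form that Lemma 1 of [13] takes in our setting. Let $\mathcal F_t$ be generated by the trajectories of the black cards up to time $t$.

LEMMA 1. *We have $f_t=\mathbf E(\sigma_tf_0\mid\mathcal F_t)$.*

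PROOF. Prescribing the black trajectories is the same as prescribing the outcomes of the switches through which they pass. Given this event, the other switches are still independent and fair. Hence $\mathbf E(\sigma_t\mid\mathcal F_t)$ is obtained from $\pi_t\cdots\pi_1$ by replacing each of the other switches by its mean. □

Next comes the expansion of the second moment.

LEMMA 2. *For every query $q$,*

$$a(q)=\mathbf E\big(\mathbf 1(U_s\subset B_s)\langle g_s,f_s\rangle^2\big)+\mathcal Ka(q). \tag{3}$$

PROOF. Let $Z_i=\mathbf 1(U_i\subset B_i)\langle g_i,f_i\rangle^2$, so that $a(q)=\mathbf EZ_t$. The indicator does not depend on $i$, because both sets move under the same permutations. We have

$$\langle g_i,f_i\rangle=\langle g_i,A_i(B_i)f_{i-1}\rangle,\qquad\langle g_{i-1},f_{i-1}\rangle=\langle g_i,A_i(U_i)f_{i-1}\rangle.$$

Consequently $Z_i=Z_{i-1}$ outside the event

$$G_i=\{e_i\cap U_i=\varnothing,\ \ U_i\subset B_{i-1},\ \ e_i\cap B_{i-1}\ne\varnothing\}.$$

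The event $G_i$ is determined by the switches other than $\pi_i$. On $G_i$, so is $g_{i-1}=\Pi_ig_i$, and

$$\langle g_i,f_i\rangle=\langle g_{i-1},f_{i-1}\rangle\pm\tfrac12\big(g_i(x_i)-g_i(y_i)\big)\big(f_{i-1}(x_i)-f_{i-1}(y_i)\big),$$

with a fair sign determined by $\pi_i$. Therefore

$$\mathbf E(Z_i-Z_{i-1})=\tfrac12\mathbf E\big(\mathbf 1(G_i)\,\Delta_i\,(f_{i-1}(x_i)-f_{i-1}(y_i))^2\big).$$

Since $f_{i-1}$ vanishes on $B_{i-1}$,

$$\begin{aligned}&\mathbf 1(e_i\cap B_{i-1}\ne\varnothing)\,(f_{i-1}(x_i)-f_{i-1}(y_i))^2\\&\qquad=\mathbf 1(x_i\in B_{i-1})f_{i-1}(y_i)^2+\mathbf 1(y_i\in B_{i-1})f_{i-1}(x_i)^2.\end{aligned}$$

Now condition on $\pi_{i+1},\dots,\pi_t$. This fixes $U_i$ and $\Delta_i$ and does not change the law of $(B_{i-1},f_{i-1})$. We obtain

$$\mathbf E(Z_i-Z_{i-1})=\tfrac12\mathbf E\big(\Delta_i\,(a(q_i')+a(q_i''))\big).$$

Summing over $s<i\le t$ gives (3). □

The next lemma bounds the first term of (3), and also the value of a query with many witnesses. Put $\theta=0.95$.

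LEMMA 3. *Suppose that $\pi_1,\dots,\pi_s$ form a good network, that $|B_0|\le4n/5$ and that $\sum_zf_0(z)=0$. Then for every fixed $g\in\mathbf R^V$ and every query $(t,U,v)$,*

$$\mathbf E\langle g,f_s\rangle^2\le\frac3n\|f_0\|_2^2\,\|g\|_2^2, \tag{4}$$

$$a(t,U,v)\le\frac{25}n\|f_0\|_2^2\,\theta^{|U|}. \tag{5}$$

PROOF. By Lemma 1 and Jensen's inequality, the left side of (4) is at most $\mathbf EX^2$, where

$$X=\langle g,\sigma_sf_0\rangle=\sum_zf_0(z)g(\sigma_sz).$$

Since $Jf_0=0$, we have $|\mathbf EX|\le\|f_0\|_2\|g\|_2/(8n)$. For each card $z$, consider the martingale $\mathbf E(g(\sigma_sz)\mid\pi_1,\dots,\pi_i)$. It can change at time $i$ only if card $z$ enters the $i$th switch. So at most two of these martingales change at any time. By Cauchy–Schwarz and the orthogonality of martingale increments,

$$\operatorname{var}X\le2\sum_zf_0(z)^2\operatorname{var}g(\sigma_sz)\le\frac9{4n}\|f_0\|_2^2\|g\|_2^2.$$

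This proves (4).

For (5) we use a form of Liggett's correlation inequality [12]. Let $\psi\ge0$ and $\psi_t=\mathbf E(\sigma_t\psi)$. Then for all $S\subset V$,

$$\mathbf E\prod_{y\in S}(\sigma_t\psi)(y)\le\prod_{y\in S}\psi_t(y). \tag{6}$$

Indeed, by induction on $t$ the left side is at most $\mathbf E\prod_{y\in S}\psi_{t-1}(\pi_ty)$. This equals the right side if $|S\cap e_t|\le1$. If $e_t\subset S$, use the inequality between the arithmetic and geometric means.

Fix $z\notin B_0$, and take $\psi=\mathbf 1_{B_0}+\frac n{25}\delta_z$ and $S=U\cup\{v\}$. The first $t$ switches form a good network, so $\psi_t\le\frac98(\frac45+\frac1{25})\le\theta$. Thus (6) gives

$$\frac n{25}\,\mathbf P(\sigma_tz=v,\ U\subset B_t)\le\theta^{|U|}.$$

Finally, $B_t$ is $\mathcal F_t$-measurable, so Lemma 1 and Jensen's inequality give

$$a(t,U,v)\le\sum_{z\notin B_0}f_0(z)^2\,\mathbf P(\sigma_tz=v,\ U\subset B_t),$$

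and (5) follows. □

To count witnesses we use the potential

$$\Phi(q)=\mathbf E\sum_{z\in V}g_s(z)^{3/2}.$$

Lemma 9 in Section 4 shows that, for every sequence of switches,

$$\mathcal K\Phi\le6\Phi. \tag{7}$$

With this we can prove the contraction.

LEMMA 4. *There is a universal $n_0$ such that the following holds for $n\ge n_0$. Suppose that the hypotheses of Lemma 3 hold and that $\pi_{s+1},\dots,\pi_T$ also form a good network. Then*

$$\mathbf E\|f_T\|_2^2\le n^{-1/200}\|f_0\|_2^2.$$

PROOF. Let $\alpha=25\|f_0\|_2^2/n$ and $m=\lfloor\frac14\log_7n\rfloor$. The vectors $g_s$ and $f_s$ are independent, and $\|g_s\|_2^2\le\sum_zg_s(z)^{3/2}$. Hence (3) and (4) give

$$a\le\alpha\Phi+\mathcal Ka. \tag{8}$$

We claim that every query $q$ with $j\le m$ witnesses satisfies

$$a(q)\le\alpha\big(\theta^m+7^{m-j}\Phi(q)\big). \tag{9}$$

For $j=m$ this follows from (5). Suppose that $j<m$ and that the claim holds for $j+1$. Then (8), (7) and $\mathcal K1\le1$ give

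$$a(q)\le\alpha\big(\theta^m+(1+6\cdot7^{m-j-1})\Phi(q)\big),$$

which implies (9).

For $q=(T,\varnothing,v)$, the vector $g_s$ is a row of the one-card matrix of the second network. Therefore $\Phi(q)\le\max_zg_s(z)^{1/2}\le2n^{-1/2}$. Summing (9) over $v$, we get

$$\mathbf E\|f_T\|_2^2\le25\,(\theta^m+2n^{-1/4})\|f_0\|_2^2.$$

Since $\log(1/\theta)/(4\log7)>1/160$, the lemma follows. □

LEMMA 5. *Let $n\ge n_0$, and let $\sigma$ be the output of $2000$ successive good networks. For any distinct cards $z_1,\dots,z_k$ with $k\le4n/5$, the law of $(\sigma z_1,\dots,\sigma z_k)$ is within total variation distance $1/n$ of the uniform law on $k$-tuples of distinct positions.*

PROOF. By Lemma 12 of [13], the distance is at most $\sum_{b=0}^{k-1}\mathbf ED_b$. Here $D_b$ is the distance between the conditional law of $\sigma z_{b+1}$ given $\sigma z_1,\dots,\sigma z_b$ and the uniform law on the remaining positions.

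Fix $b$, and run the chameleon process from

$$B_0=\{z_1,\dots,z_b\},\qquad f_0=\delta_{z_{b+1}}-\frac{\mathbf 1_{V\setminus B_0}}{n-b}.$$

Let $T$ be the final time. By Lemma 1, $f_T$ is the conditional law of $\sigma z_{b+1}$ given the black trajectories, minus the uniform law on $V\setminus B_T$. By convexity,

$$\mathbf ED_b\le\tfrac12\mathbf E\|f_T\|_1\le(n\,\mathbf E\|f_T\|_2^2)^{1/2}.$$

The hypotheses on $(B_0,f_0)$ in Lemma 4 are preserved by the process. We may therefore apply that lemma conditionally to each of the $1000$ consecutive pairs of networks. Since $\|f_0\|_2\le1$, this gives $\mathbf E\|f_T\|_2^2\le n^{-5}$, and hence $\mathbf ED_b\le n^{-2}$. □

We can now treat the whole deck.

THEOREM 6. *There is a universal integer $K$ with the following property. For every $n\ge2$, the law $\mu$ of the output of any $K$ successive good networks on $n$ positions satisfies*

$$\|\mu-\mathcal U\|\le\frac1{10n}.$$

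PROOF. Suppose first that $n$ is large. Divide $V$ into four sets $V_1,\dots,V_4$, each of size at least $n/5$. By Lemma 5, a run of $2000$ good networks mixes the cards outside any one $V_i$ to within $1/n$. Such a run contains a fair switch, so its output is even with probability $1/2$.

Proposition 13 in Section 6.1 now shows that eight runs bring the whole deck within $Cn^{-1/2}$ of $\mathcal U$. Since $\|\mu*\mu'-\mathcal U\|\le2\|\mu-\mathcal U\|\,\|\mu'-\mathcal U\|$, the distance after twenty-four runs is at most $Cn^{-3/2}$. This is less than $1/(10n)$ for large $n$.

The finitely many remaining values of $n$ are covered by Proposition 14. Appending networks cannot increase the distance, so one value of $K$ works for all $n$. □

Many shuffles contain other randomness besides fair switches. Suppose that each step of a shuffle consists of drawing a network from a fixed distribution, independently of the past, and running it. This is the setting of the shuffles with collisions studied in [14]. Let $P_t$ be the one-card matrix of the first $t$ steps, conditional on the networks drawn. We write $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm.

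COROLLARY 7. *If $\mathbf E\|P_t-J\|_{\rm HS}^2\le1/n$, then $\tau_{\rm mix}\le Ct$.*

PROOF. By (2) and independence, $\mathbf E\|P_{jt}-J\|_{\rm HS}^2\le n^{-j}$. So the network formed by $jt$ steps fails to be good with probability at most $64n^{2-j}$. Choose a universal $j$ that makes this at most $1/(8K)$ for all $n\ge2$. Conditioning on the networks and applying Theorem 6, we get $\|\mu_{Kjt}-\mathcal U\|\le\frac18+\frac1{20}$. □

**4. Counting witnesses.** This section proves (7). The use of an exponent strictly between 1 and 2 is modeled on the hypercontractive inequality [2]. The additional issue here is that each new witness changes the process.

For $t\ge s$ and $U\subset V$, let $U_i$ be the backward evolution of $U_t=U$, and put

$$M(t,U)=A_t(U_t)A_{t-1}(U_{t-1})\cdots A_{s+1}(U_{s+1}).$$

For the query $(t,U,v)$, we then have $g_s(z)=M(t,U)(v,z)$. We first bound the effect of one more witness on this matrix.

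LEMMA 8. *Let $u,v\notin U$ be distinct, let $z\in V$, and let $p=M(t,U)\delta_z$. Then*

$$\mathbf E\big(M(t,U\cup\{u\})(v,z)^{3/2}\big)\le\mathbf E\big((p(u)+p(v))^{3/2}\big).$$

PROOF. Condition on the backward trajectories of the cards that occupy $U$ at time $t$. As in Lemma 1, this fixes the switches with $e_i\cap U_i\ne\varnothing$ and leaves the others independent and fair. The vectors defined by

$$p_s=\delta_z,\qquad p_i=A_i(U_i)p_{i-1} \tag{10}$$

are now deterministic, and $p_t=p$.

Let $b_t=u$ and $b_{i-1}=\pi_ib_i$ be the positions of the new witness. Let $h_t=\delta_v$ and $h_{i-1}=A_i(U_i\cup\{b_i\})h_i$, so that $h_i(b_i)=0$. Put

$$X_i=\langle h_i,p_i\rangle,\qquad Y_i=p_i(b_i).$$

Consider the step from $i$ to $i-1$. If $e_i$ meets $U_i$, or if it misses $b_i$, then neither quantity changes. Otherwise $e_i=\{b_i,w\}$ with $w\notin U_i$. In this case, with $\eta=\frac12(p_{i-1}(b_i)-p_{i-1}(w))$,

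$$X_{i-1}=X_i-\xi\,h_i(w)\,\eta,\qquad Y_{i-1}=Y_i+\xi\eta,$$

where $\xi$ is a fair sign determined by $\pi_i$. The expected change in $X(X+Y)$ is therefore

$$-h_i(w)(1-h_i(w))\,\eta^2\le0.$$

Since $X,Y\ge0$, the conditional expectation of $X_s^2$ is at most

$$X_t(X_t+Y_t)=p(v)(p(v)+p(u))\le(p(u)+p(v))^2.$$

Now $X_s=h_s(z)=M(t,U\cup\{u\})(v,z)$. Apply Jensen's inequality to pass to the power $3/2$, and remove the conditioning. □

LEMMA 9. *Every query $q$ satisfies $\mathcal K\Phi(q)\le\frac{16}3\Phi(q)$.*

PROOF. Let $q=(t,U,v)$. For $z\in V$, let $p_i^z$ be the vectors (10). Condition on $\pi_{i+1},\dots,\pi_t$ and suppose that $e_i\cap U_i=\varnothing$, so that $U_{i-1}=U_i$. Lemma 8, applied at time $i-1$, bounds both $\Phi(q_i')$ and $\Phi(q_i'')$ by the conditional expectation of $\sum_z(p^z_{i-1}(x_i)+p^z_{i-1}(y_i))^{3/2}$. It therefore suffices to prove, for each $z$ and each outcome of the switches, that

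$$\sum_{i=s+1}^t\Delta_i\big(p^z_{i-1}(x_i)+p^z_{i-1}(y_i)\big)^{3/2}\le\tfrac{16}3\,g_s(z)^{3/2}. \tag{11}$$

Drop the superscript $z$. The inner product $\omega=\langle g_i,p_i\rangle$ does not depend on $i$, and $\omega=g_s(z)=p_t(v)$. Let

$$W_i=\sum_yp_i(y)\,g_i(y)^{3/2}.$$

Then $W_s\ge0$ and $W_t=\omega$. If $e_i$ meets $U_i$, then $W_i=W_{i-1}$ and $\Delta_i=0$.

Suppose that $e_i$ misses $U_i$. Write $r=p_{i-1}(x_i)+p_{i-1}(y_i)$, and let $\bar g\pm\eta$ be the two values of $g_i$ on $e_i$. On $e_i$ we have $p_i=r/2$ and $g_{i-1}=\bar g$. In particular, $r\bar g\le\omega$ and $\Delta_i=2\eta^2$. If $\bar g=0$, then again $W_i=W_{i-1}$ and $\Delta_i=0$. Otherwise we use

$$(1+x)^{3/2}+(1-x)^{3/2}\ge2+\tfrac34x^2\qquad(|x|\le1),$$

which holds because the left side is even and has second derivative at least $3/2$. It gives

$$W_i-W_{i-1}=\frac r2\Big((\bar g+\eta)^{3/2}+(\bar g-\eta)^{3/2}-2\bar g^{3/2}\Big)\ge\frac3{16}\,\frac{r\Delta_i}{\bar g^{1/2}}.$$

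Combining this with $r\bar g\le\omega$, we find that

$$\Delta_i\,r^{3/2}\le\tfrac{16}3\,\omega^{1/2}(W_i-W_{i-1}).$$

Summing over $i$ proves (11). □

**5. Reduction to two cards.** We now verify the hypothesis of Corollary 7. Consider a shuffle whose step is generated by drawing a random pair $(R,e)$, running a fair switch on $e$, and then applying the permutation $R$. We allow $e=\varnothing$, meaning that there is no switch. Let $A$ be the one-card matrix of this step, given $(R,e)$.

THEOREM 10. *Suppose that $A$ and its transpose have the same law. Suppose also that, for some $\kappa>0$,*

$$\mathbf P(x\in e)=\kappa\quad\text{for all }x\in V,\qquad\mathbf P(A=I)\ge\kappa/2.$$

*Let $\tau_2$ be the relaxation time of the chain formed by the positions of two labeled cards. Then*

$$\tau_{\rm mix}\le C(\tau_2+\kappa^{-1})\log n.$$

PROOF. As in the study of averaging processes [1], we consider two copies of one card that use the same $(R,e)$ but independent coins. Their transition matrix on $V\times V$ is $Q=\mathbf E(A\otimes A)$, which is symmetric. Let $D$ be the diagonal of $V\times V$. Let $\lambda$ be the largest absolute value of an eigenvalue of $Q$ on the functions with sum zero. The projection of $\mathbf 1_D$ onto the constants has norm 1, so

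$$\mathbf E\|P_t-J\|_{\rm HS}^2=\langle\mathbf 1_D,Q^t\mathbf 1_D\rangle-1\le n\lambda^t. \tag{12}$$

All eigenvalues of $Q$ are at least $-1+\kappa$, because $\mathbf P(A=I)\ge\kappa/2$. To bound the spectral gap, let $F$ be a function on $V\times V$, shifted so that its sum over $D^c$ is zero. Put

$$\mathcal E=\tfrac12\sum_{w,w'}Q(w,w')(F(w)-F(w'))^2.$$

From $(x,y)\in D^c$, the two copies move exactly like two cards unless $e=\{x,y\}$. In that case they make each of the two moves within $D^c$ with probability $1/4$ instead of $1/2$. Hence on $D^c\times D^c$ the matrix $Q$ is entrywise at least half the two-card transition matrix, and

$$\sum_{D^c}F^2\le2\tau_2\,\mathcal E. \tag{13}$$

Next, $Q(w,D^c)=\kappa/2$ for $w\in D$, and $Q(w',D)\le\kappa/2$ for $w'\in D^c$. Using $F(w)^2\le2(F(w)-F(w'))^2+2F(w')^2$ and the symmetry of $Q$, we get

$$\frac\kappa2\sum_DF^2=\sum_{w\in D,\,w'\in D^c}Q(w,w')F(w)^2\le2\mathcal E+\kappa\sum_{D^c}F^2.$$

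Together with (13), this gives $\sum F^2\le(6\tau_2+4\kappa^{-1})\mathcal E$. Therefore $\lambda\le1-(6\tau_2+4\kappa^{-1})^{-1}$. The theorem follows from (12) and Corollary 7. □

Durrett's conjecture is now a short deduction.

THEOREM 11. *For all $1\le L<n$, the $L$-reversal chain satisfies*

$$c\max(n,n^3/L^3)\log n\le\tau_{\rm mix}\le C\max(n,n^3/L^3)\log n.$$

PROOF. The lower bound is proved in Section 7. For the upper bound we exhibit switches inside the chain, as in [14]. A fair switch on $\{x,x+\ell\}$ followed by $R_{x,\ell}$ produces either $R_{x,\ell}$ or $R_{x+1,\ell-2}$, with probability $1/2$ each. The latter is understood to be the identity when $\ell\le2$.

Let $\varepsilon=1/(n(L+1))$. For each $x$ and each $1\le\ell\le L$, use this network with probability $\varepsilon/2$. These choices supply at most half of the probability $\varepsilon$ due to each $(x,\ell)$ with $\ell\ge1$. They also supply at most half of the probability $n\varepsilon$ due to the identity. Supply the rest by reversals without a switch.

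The resulting step is that of the $L$-reversal chain. Every matrix $A$ is symmetric, since $R_{x,\ell}$ is an involution that preserves $\{x,x+\ell\}$. Moreover,

$$\kappa=L\varepsilon\in\Big[\frac1{2n},\frac1n\Big],\qquad\mathbf P(A=I)\ge\frac{n\varepsilon}2\ge\frac\kappa2.$$

The main theorem of [3] states that the continuous-time chain that applies each $R_{x,\ell}$, $1\le\ell\le L$, at rate $1/(nL)$ has relaxation time at most $C\max(n,n^3/L^3)$. The spectral gap of our chain is $L/(L+1)$ times the gap of that one. Passing to two cards cannot decrease the gap. Hence $\tau_2\le C\max(n,n^3/L^3)$, and Theorem 10 applies. □

The same method works when the switch is always in one place.

PROPOSITION 12. *Let $S$ be a multiset of permutations of $\{1,\dots,n\}$, invariant under inversion, whose random walk on ordered pairs of distinct points has spectral gap $\gamma>0$. At each step, with probability $1/2$ apply a uniform element of $S$, and otherwise run a fair switch on $\{1,2\}$. Then $\tau_{\rm mix}\le C\gamma^{-1}n\log n$.*

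PROOF. We keep the notation of the proof of Theorem 10. Here $Q=\frac12Q_S+\frac12\Pi\otimes\Pi$, where $Q_S$ is the walk on $V\times V$ generated by $S$ and $\Pi$ averages positions 1 and 2. So $Q$ is symmetric and its eigenvalues are at least $-1/2$.

The walk $Q_S$ preserves $D$ and $D^c$, and has gap at least $\gamma$ on each. If $\bar F$ is the mean of $F$ on $D$, then

$$\sum_{D^c}F^2+\sum_D(F-\bar F)^2\le2\mathcal E/\gamma,\qquad(F(1,1)-F(1,2))^2\le8\mathcal E.$$

Since $\gamma\le2$, these give $\bar F^2\le C\mathcal E/\gamma$, and hence $\sum F^2\le Cn\mathcal E/\gamma$. Apply (12) and Corollary 7. □

If $S$ consists of two independent uniform permutations and their inverses, then $\gamma\ge c$ with probability tending to one [8]. On that event the mixing time has order exactly $n\log n$, because $t$ steps can produce at most $6^t$ permutations.

**6. Technical details.** It remains to supply the two propositions used in the proof of Theorem 6.

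6.1. *From most of the cards to all of them.* The following argument is due to OpenAI [16, 17]. We give a version with four blocks. Besides basic character theory, it uses the estimate of Liebeck and Shalev [11]

$$\sum_\rho\frac1{d_\rho}=2+O(1/n), \tag{14}$$

where $\rho$ ranges over the irreducible representations of the symmetric group $S_n$ and $d_\rho$ is the dimension of $\rho$. Let $\zeta<\infty$ be the supremum of this sum over $n$.

PROPOSITION 13. *Let $V_1,\dots,V_4$ be a partition of $V$. Let $\mu^1,\dots,\mu^8$ be laws of random permutations of $V$, each of which is even with probability $1/2$. Suppose that under each $\mu^j$, and for each $i$, the restriction of the permutation to $V\setminus V_i$ is within total variation distance $1/n$ of a uniform injection. Then*

$$\|\mu^8*\cdots*\mu^1-\mathcal U\|\le Cn^{-1/2}.$$

PROOF. Let $H_i$ be the group of permutations supported on $V_i$. Knowing the restriction of $\sigma$ to $V\setminus V_i$ is the same as knowing the coset $\sigma H_i$. Call a coset *heavy* if its $\mu^j$-measure exceeds twice its uniform measure. For each $i$, the heavy cosets have total $\mu^j$-measure at most $2/n$. Deleting them for all four $i$ leaves a measure $\nu_j\le\mu^j$, of mass at least $1-8/n$, such that

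$$\nu_j(\sigma H_i)\le2|H_i|/n!\qquad\text{for all }\sigma\text{ and }i. \tag{15}$$

We regard measures as elements of the group algebra and write $\nu^*(\sigma)=\nu(\sigma^{-1})$.

Fix an irreducible unitary representation $\rho$ of dimension $d$. Let

$$E_i=\sum_{\beta:\,d_\beta\le d^{1/4}}\frac{d_\beta}{|H_i|}\sum_{h\in H_i}\chi_\beta(h)\,h,$$

where $\beta$ ranges over irreducible representations of $H_i$ and $\chi_\beta$ is the character of $\beta$. The $\rho(E_i)$ are commuting orthogonal projections. Each irreducible constituent of the restriction of $\rho$ to $H_1\times\cdots\times H_4$ has dimension at most $d$, so one of its four factors has dimension at most $d^{1/4}$. Hence $\sum_i\rho(E_i)\ge I$.

The coefficients of $E_i$ are bounded in absolute value by

$$\frac1{|H_i|}\sum_{\beta:\,d_\beta\le d^{1/4}}d_\beta^2\le\frac{\zeta d^{3/4}}{|H_i|}.$$

The element $\nu_jE_i\nu_j^*$ is positive semidefinite in the regular representation, which contains $d$ copies of $\rho$. So, by (15),

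$$d\operatorname{tr}\rho(\nu_jE_i\nu_j^*)\le n!\sum_\sigma\sum_{h\in H_i}\nu_j(\sigma)E_i(h)\nu_j(\sigma h)\le2\zeta d^{3/4}.$$

Summing over $i$ gives $\|\rho(\nu_j)\|_{\rm HS}^2\le8\zeta d^{-1/4}$. Therefore $\nu=\nu_8*\cdots*\nu_1$ satisfies $\|\rho(\nu)\|_{\rm HS}^2\le Cd^{-2}$.

The measure $\nu$ is obtained from $\mu^8*\cdots*\mu^1$ by removing mass at most $64/n$. In particular, the transforms of $\nu-\mathcal U$ at the trivial and sign representations are $O(1/n)$. By Cauchy–Schwarz and the Plancherel formula, as in [6], followed by (14),

$$\|\nu-\mathcal U\|_1^2\le\sum_\rho d_\rho\|\rho(\nu-\mathcal U)\|_{\rm HS}^2\le\frac C{n^2}+C\sum_{\rho:\,d_\rho>1}\frac1{d_\rho}\le\frac Cn.$$

Restoring the removed mass completes the proof. □

6.2. *Decks of bounded size.* A short argument is needed here, because networks on a fixed set of positions can be arbitrarily long.

PROPOSITION 14. *For each $n\ge2$ there is $\beta<1$ such that the law of the output of any $k$ successive good networks on $n$ positions is within $\sqrt{n!}\,\beta^k$ of $\mathcal U$.*

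PROOF. For a set $G$ of pairs, let $E_G$ be the orthogonal projection of $\ell^2(S_n)$ onto the functions invariant under left multiplication by the transpositions of those pairs. A switch on $e$ acts on distributions as $E_{\{e\}}$. Let $N$ be the operator of a sequence of switches, and let $G$ be the set of pairs it uses. We show by induction on $j=|G|$ that $\|N-E_G\|_{\rm op}\le\beta_j$, for some $\beta_j\in(0,1)$ depending only on $n$ and $j$.

For $j=0$, take $\beta_0=1/2$. For $j\ge1$, let $e$ be the pair whose first use comes last, and let $G'=G\setminus\{e\}$. Splitting the sequence at that use, write $N=N''E_{\{e\}}N'$. The operator $N'$ is the identity on the range of $E_{G'}$. It preserves the orthogonal complement of that range and has norm at most $\beta_{j-1}$ there. Hence

$$N'=\big(E_{G'}+\beta_{j-1}(I-E_{G'})\big)Z,$$

where $Z$ is a contraction commuting with $E_G$.

The operator $E_{\{e\}}(E_{G'}+\beta_{j-1}(I-E_{G'}))$ preserves the norm of a vector only if that vector is fixed by both $E_{G'}$ and $E_{\{e\}}$. Its norm on the range of $I-E_G$ is therefore less than 1. There are finitely many choices of $(G',e)$, which completes the induction.

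In a good network the graph $G$ is connected, since otherwise $P$ would fix the indicator of a component. Then $E_G$ is the projection onto the constants. The proposition follows from Cauchy–Schwarz, with $\beta=\max_j\beta_j$. □

**7. Lower bounds.** For completeness we prove the lower bound in Theorem 11, uniformly in $L$. Both arguments follow Durrett [7]. Since $\tau_{\rm mix}\ge1$, we may assume that $n$ is large. In this section $\sigma_t$ is the permutation after $t$ steps of the $L$-reversal chain.

Suppose first that $L\le n^{2/3}$. We use Wilson's method [18]. The displacement $X$ of a card in one step has a symmetric law that does not depend on its position. It satisfies $|X|\le L$, and $\mathbf EX^2$ has order $L^3/n$. Thus $\gamma=\mathbf E(1-\cos(2\pi X/n))$ has order $L^3/n^3$. The statistic

$$\Psi_t=\sum_z\cos\big(2\pi(\sigma_tz-z)/n\big)$$

satisfies $\Psi_0=n$, $\mathbf E(\Psi_{t+1}\mid\sigma_t)=(1-\gamma)\Psi_t$ and $|\Psi_{t+1}-\Psi_t|\le CL^2/n$. It follows that

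$$\operatorname{var}\Psi_{t+1}\le(1-\gamma)^2\operatorname{var}\Psi_t+CL^4/n^2.$$

Hence $\operatorname{var}\Psi_t\le CnL\le Cn^{5/3}$ for all $t$. The same bound holds under $\mathcal U$, where the mean is zero. For $t\le(\log n)/(20\gamma)$ we have $\mathbf E\Psi_t\ge n^{0.9}$. Chebyshev's inequality then gives $\|\mu_t-\mathcal U\|=1-o(1)$.

Now suppose that $L>n^{2/3}$. Say that the step $R_{x,\ell}$ *cuts* the edges $\{x-1,x\}$ and $\{x+\ell,x+\ell+1\}$. Two adjacent cards remain adjacent unless the edge between them is cut. Each edge is cut with the same probability $p\le2/n$, and two given edges are both cut with probability at most $2/(nL)$.

Let $N_t$ be the number of initially adjacent pairs of cards that have not been cut apart by time $t$, and take $t\le\frac14n\log n$. Then $\mathbf EN_t=n(1-p)^t\ge\frac12\sqrt n$. Two given pairs both survive with probability at most

$$\Big(1-2p+\frac2{nL}\Big)^t\le(1+o(1))(1-p)^{2t}.$$

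By Chebyshev's inequality, $N_t\ge\frac14\sqrt n$ with probability $1-o(1)$. Under $\mathcal U$, however, the expected number of initially adjacent pairs that are adjacent is $2n/(n-1)$. So again $\|\mu_t-\mathcal U\|=1-o(1)$, and Theorem 11 is proved.
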